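\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Nm}{\mathrm{Nm}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\A{\mathbb A}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}

\begin{document}

\title{On the level of real function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The level of a field is the least number of squares whose sum is $-1$. Pfister proved that the function field of a real variety of dimension $d$ with no real points has level at most $2^d$. We show that its level is at most $2d+2$. We also compute the best possible bound whenever $d+1$ is not a power of two: it is the largest power of two not exceeding $2d$. We deduce that positive semidefinite polynomials in $2^k-1$ variables are sums of $2^{k+1}$ squares of rational functions, and that this fails in $2^k+1$ variables.
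\end{abstract}
\maketitle

\section*{Introduction}

Artin's solution to Hilbert's $17$th problem \cite{Artin} expresses any positive semidefinite $f\in\R[x_1,\dots,x_d]$ as a sum of squares of rational functions. It says nothing about where the poles of these functions must lie, or about how many of them are needed. The first question leads to the bad points of $f$, studied by Benoist in \cite{bad}. This article is concerned with the second.

The \textit{Pythagoras number} $p(K)$ of a field $K$ is the least $p$ such that all sums of squares in $K$ are sums of $p$ squares. If $K$ is \textit{nonreal}, that is, if $-1$ is a sum of squares in $K$, its \textit{level} $s(K)$ is the least number of terms in such a sum. The level is always a power of two, and $p(\R(x_1,\dots,x_{d+1}))$ is governed by the largest level $s_d$ of a nonreal field of transcendence degree $d$ over $\R$ (see Theorem \ref{pfister}).

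In 1967, Pfister \cite[Theorems 1 and 2]{Pfister} proved that
$$p(\R(x_1,\dots,x_d))\leq 2^d\hspace{1em}\textrm{ and }\hspace{1em}s_d\leq 2^d.$$
Both bounds are attained when $d\leq 2$, by work of Cassels, Ellison and Pfister \cite{CEP}. Whether they are optimal in general is a question of Pfister, recently taken up by Benoist and Wittenberg \cite[\S 1.3]{BW}. They have been improved for polynomials of low degree \cite{lowdeg} and for varieties satisfying geometric hypotheses (see \cite[\S 7]{BW} and \cite[\S 8.5]{Wu}). In the other direction, one has $p(\R(x_1,\dots,x_d))\geq d+2$ for $d\geq 2$ by \cite{CEP}, and anisotropic quadrics show that $s_d\geq 2^k$ if $d\geq 2^k-1$.

Our main theorem replaces Pfister's exponential bound with a linear one.

\begin{thm}[Theorem \ref{level}]
\label{th1}
Let $K$ be a nonreal field of transcendence degree $d$ over $\R$. If $d\leq 2^k-2$, then $s(K)\leq 2^k$. In particular, one always has $s(K)\leq 2d+2$.
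\end{thm}

Our second theorem shows that this is the correct rate of growth, including the factor $2$.

\begin{thm}[Theorem \ref{example}]
\label{th2}
For all $k\geq 1$, there exists a smooth projective real variety of dimension $2^k$ with no real points whose function field has level $2^{k+1}$.
\end{thm}

Purely transcendental extensions do not change the level. These two results therefore combine to give
$$s_d=2^{k+1}\hspace{1em}\textrm{ for }\hspace{1em}2^k\leq d\leq 2^{k+1}-2.$$
This computes $s_d$ in all dimensions other than $d=2^k-1$. In those, our arguments leave the two possibilities $2^k$ and $2^{k+1}$.

Here are the consequences for Hilbert's $17$th problem.

\begin{thm}[Theorems \ref{pyth} and \ref{pythlower}]
\label{th3}
Fix $k\geq 1$.
\begin{enumerate}
\item[(i)] If $d<2^k$, all positive semidefinite $f\in\R[x_1,\dots,x_d]$ are sums of $2^k+d+1$ squares, hence of $2^{k+1}$ squares, in $\R(x_1,\dots,x_d)$.
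\item[(ii)] If $d>2^k$, some positive semidefinite $f\in\R[x_1,\dots,x_d]$ is not a sum of $2^{k+1}$ squares in $\R(x_1,\dots,x_d)$.
\end{enumerate}
\end{thm}

For instance, sixteen squares suffice in seven variables, where Pfister's bound is $128$, and they do not suffice in nine variables. We do not determine the exact value of $p(\R(x_1,\dots,x_d))$.

\vspace{1em}

Let us describe the proof of Theorem \ref{th1}. Set $n:=2^k$, and view a model of $K$ as a finite cover of the torus $(S^1)^d$. For topological reasons, $-1$ becomes a sum of $n$ squares once the Nash functions on $(S^1)^d$ are adjoined to $K$. We get rid of these Nash functions one circle at a time, by taking norms.

Done naively, each of these $d$ steps doubles the number of squares. The trouble is that the relevant field extensions may have even degree, in which case the norm of $-1$ is $1$. An element with negative norm must instead take different signs on different sheets of the corresponding cover, and there is no obvious reason why such an element should be a sum of $n$ squares. The next statement supplies this reason. It is the core of the article.

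\begin{thm}[Theorem \ref{key}]
\label{th4}
Let $n\geq 4$ be a power of two. Let $L$ be a field of transcendence degree $\leq n-2$ over $\R$ in which $-1$ is a sum of $n$ squares. If $z\in L^*$ is such that $(z^2-1)(9-z^2)$ is a sum of two squares in $L$, then $z$ is a sum of $n$ squares in $L$.
\end{thm}

Every element of $L$ is a sum of $n+1$ squares, so the point is to save one square. To do so, we deform the identity $x_1^2+\dots+x_n^2+1=0$ into an isotropic vector of a quadratic form with as many positive coefficients as possible turned negative, along a connected component of the real locus of a curve. The parameter space of this deformation is built by eliminating $x_{n-2},\dots,x_1$ in turn. The hypothesis on the transcendence degree makes the two remaining coordinates algebraic over these.

Theorem \ref{th4} is proven in Section \ref{secdef}, and the descent is carried out in Section \ref{secdesc}. Both use the Stone--Weierstrass theorem, and we make no claim over non-archimedean real closed fields.

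Theorem \ref{th2} is proven in Section \ref{seclower}. As in \cite{BW}, we exploit the powers of the class $\omega$ of the double cover given by complex conjugation. We combine this with a degeneration argument of Benoist and Ottem \cite{BO}.

\subsection*{Notation}

All fields contain $\R$. We let $\langle a_1,\dots,a_n\rangle$ be the diagonal quadratic form with coefficients $a_i$, and $n\times\varphi$ be the orthogonal sum of $n$ copies of $\varphi$. The set of nonzero values of $\varphi$ over a field $K$ is $D_K(\varphi)$, and we write $D_K(n):=D_K(n\times\langle 1\rangle)$. The norm of a finite locally free algebra is denoted by $\Nm$. If $X$ is a geometrically integral real variety, then $K(X)$ is the function field of $X_K$. We set
$$G(z):=(z^2-1)(9-z^2).$$

\section{Generalities on quadratic forms and factorizations}
\label{secgen}

A \textit{Pfister form} is a tensor product of forms $\langle 1,a_i\rangle$. We will use the following classical theorems.

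\begin{thm}[{Pfister, see \cite[X, \S 1 and XI, \S\S 2, 5]{Lam}}]
\label{pfister}
Let $K$ be a field and let $n$ be a power of two.
\begin{enumerate}
\item[(i)] An isotropic Pfister form is hyperbolic. The nonzero values of a Pfister form are its similarity factors. In particular, $D_K(n)$ is a group.
\item[(ii)] If $K$ is nonreal, then $s(K)$ is a power of two.
\item[(iii)] If $K$ is formally real, then $p(K(x))\leq 2n$ if and only if all nonreal finite extensions of $K$ have level $\leq n$.
\end{enumerate}
\end{thm}

\begin{thm}[{Scharlau's norm principle, see \cite[VII, \S 4]{Lam}}]
\label{norm}
Let $\varphi$ be a Pfister form over a field $K$, and let $s$ be a unit of a finite $K$-algebra $\cA$. If $\varphi$ represents $s$ over all the residue fields of $\cA$, then $\Nm(s)\in D_K(\varphi)$.
\end{thm}

This is usually stated when $\cA$ is a field. The general case follows, as $\Nm(s)$ is a product of powers of the norms of the images of $s$ in the residue fields.

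\begin{thm}[Witt \cite{Witt}]
\label{witt}
Let $\Gamma$ be a smooth projective connected real curve. A quadratic form of rank $\geq 3$ over $\R(\Gamma)$ that is indefinite at all but finitely many points of $\Gamma(\R)$ is isotropic.
\end{thm}

We will also need Springer's theorem that anisotropic forms remain anisotropic in extensions of odd degree \cite[VII, \S 2]{Lam}, and two elementary specialization properties. Let $\varphi_1$ and $\varphi_2$ be diagonal forms whose coefficients are units of a discrete valuation ring with uniformizer $\pi$. If $\varphi_1\perp\pi\varphi_2$ is isotropic over the fraction field, then $\varphi_1$ or $\varphi_2$ is isotropic over the residue field. By induction on the dimension, a diagonal form with unit coefficients over a regular local ring is isotropic over the residue field if it is so over the fraction field.

\vspace{1em}

Let $R$ be an $\R$-algebra, fix $c\in R^*$, and let $f\in R[X]$ be monic of degree $2m$. Consider the polynomials with indeterminate coefficients
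$$A=X^m+a_1X^{m-1}+\dots+a_m\hspace{1em}\textrm{ and }\hspace{1em}B=b_1X^{m-1}+\dots+b_m.$$
The \textit{factorization algebra} $\cA(f,c)$ is the quotient of $R[a_i,b_i]$ by the coefficients of $f-A^2-cB^2$. After adjoining $\sqrt{-c}$, it parametrizes the factorizations $f=hh'$ into monic polynomials of degree $m$, by setting $h=A+\sqrt{-c}\,B$ and $h'=A-\sqrt{-c}\,B$. It then becomes a base change of the extension
$$\R[\theta_1,\dots,\theta_{2m}]^{\mathfrak{S}_{2m}}\subset\R[\theta_1,\dots,\theta_{2m}]^{\mathfrak{S}_m\times\mathfrak{S}_m}.$$
Hence $\cA(f,c)$ is locally free of even rank $\beta:=\binom{2m}{m}$. The norm of an element is the product of its values at the $\beta$ ways of distributing the roots of $f$ between $h$ and $h'$. Given $m$ and $c=\pm1$, there are polynomials $\gamma_1,\dots,\gamma_\beta\in\R[a_i,b_i]$ that form a basis of $\cA(f,c)$ for all $f$ (apply the graded Nakayama lemma in the universal case).

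A point of $\Spec(\cA(f,c))$ is \textit{simple} if $A$ and $B$, or equivalently $h$ and $h'$, are coprime at this point. The morphism to $\Spec(R)$ is \'etale at simple points, since the linear map $(\dot{A},\dot{B})\mapsto 2A\dot{A}+2cB\dot{B}$ is then injective on pairs of polynomials of degree $<m$.

The norms in the next lemma are analogues of the reflex norms of the theory of complex multiplication.

\begin{lem}
\label{reflex}
Assume that $R=K$ is a field, and let $s\in\cA(f,c)$ be a unit.
\begin{enumerate}
\item[(i)] The form $\langle 1,c\rangle\otimes\langle 1,-c\,\Nm(s)\rangle$ represents $f$ over $K(X)$.
\item[(ii)] If $f$ has a simple root in an extension $L$ of $K$, then $\Nm(s)\in D_L(\langle 1,c\rangle)$.
\end{enumerate}
\end{lem}

\begin{proof}
The form $\langle 1,c\rangle\otimes\langle 1,-f\rangle$ is hyperbolic over the residue fields of the algebra $\cA(f,c)\otimes_KK(X)$. By Theorem \ref{norm}, the form $\langle 1,c\rangle\otimes\langle 1,-f\rangle\otimes\langle 1,-\Nm(s)\rangle$ is hyperbolic over $K(X)$. So $f$ is a similarity factor of $\langle 1,c\rangle\otimes\langle 1,-\Nm(s)\rangle$, which is isomorphic to the form in (i).

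Let $\theta\in L$ be a simple root of $f$. In any residue field of $\cA(f,c)\otimes_KL$, the vector $(A(\theta),B(\theta))$ is nonzero and isotropic for $\langle 1,c\rangle$. Theorem \ref{norm} now gives (ii).
\end{proof}

\section{Deforming a representation of $-1$}
\label{secdef}

The goal of this section is Theorem \ref{key}, which we deduce in \S\ref{parkey} from the following proposition. Here, $n$ need not be a power of two.

\begin{prop}
\label{flip}
Fix $n\geq 3$. Let $L$ be a field of transcendence degree $\leq n-2$ over $\R$ with $-1\in D_L(n)$. There exist a smooth projective geometrically connected real curve $\Gamma$ and $c,c'\in\R(\Gamma)^*$ such that:
\begin{enumerate}
\item[(i)] The form $n\times\langle 1\rangle\perp(n-2)\times\langle c\rangle\perp\langle c'\rangle$ is isotropic over $L(\Gamma)$.
\item[(ii)] Some connected component of $\Gamma(\R)$ contains both a point at which $c$ and $c'$ are positive, and a point at which $c$ and $c'$ are negative.
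\end{enumerate}
\end{prop}

In \S\ref{parelim}, we explain how to eliminate one variable from a polynomial at the cost of one copy of $\langle 1,c\rangle$. In \S\ref{parpath}, we show that this can be done along a path while keeping track of a real factorization. Proposition \ref{flip} is proven in \S\ref{parflip}.

We set $e:=n-2$ and $q_j:=x_1^2+\dots+x_j^2$. We say that a polynomial in $x_1,\dots,x_j$ is \textit{spherical} of degree $2m$ if its homogeneous part of highest degree is $q_j^m$.

\subsection{Eliminating a variable}
\label{parelim}

Fix $j\geq 1$ and $m\geq 2$, and write $q:=q_j$ and $\beta:=\binom{2m}{m}$. Choose a homogeneous polynomial $\Phi\in\Q[U,V]$, of some degree $M$, with
\begin{equation}
\label{Phi}
\begin{aligned}
\Phi(U,1)&\equiv 1 &&\bmod (U-1)^2,\\
\Phi(U,1)&\equiv 0 &&\bmod \big(U-(1-2i/m)^2\big)^{\beta}\hspace{1em}\textrm{ for }0<i<m.
\end{aligned}
\end{equation}
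Let $N>M$ be an integer, which will be chosen large in terms of $m$ and $M$ only.

Let $K$ be a field and fix $c\in K^*$. Give the $x_i$ weight $1$, give $a_i$ and $b_i$ weight $i$, and set $\sigma:=b_1/m$. An element of $K[x_1,\dots,x_j,a_i,b_i]$ is \textit{admissible} if it has the shape
\begin{equation}
\label{adm}
s=p_1\cdot\big(q^M-\Phi(c\sigma^2,q)\big)+\sigma q^{N-M-1}\,\Phi(c\sigma^2,q)+r,
\end{equation}
where $p_1\in K[x_1,\dots,x_j]$ is spherical of degree $2N-2M$ and $r$ has weight $\leq 2N-2$. The \textit{parameters} $(p_1,r)$ range over an affine space of finite dimension.

Let $f\in K[x_1,\dots,x_{j+1}]$ be spherical of degree $2m$. It is monic in $X:=x_{j+1}$, so that we may form the $K[x_1,\dots,x_j]$-algebra $\cA(f,c)$ and view $s$ as an element of it.

\begin{lem}
\label{spherical}
If $s$ is admissible, then $-c\,\Nm(s)\in K[x_1,\dots,x_j]$ is spherical of degree $2(N\beta-1)$.
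\end{lem}

\begin{proof}
Complete $K(x_1,\dots,x_j)$ with respect to the discrete valuation $-\deg$, and extend $\deg$ to an algebraic closure of the completion. Write $u\sim v$ if $\deg(u-v)<\deg(v)$. Over the unramified extension generated by $\sqrt{-q}$ and $\sqrt{-c}$, Hensel's lemma yields a factorization $f=h_+h_-$ such that the $m$ roots of $h_{\pm}$ are all $\sim\pm\sqrt{-q}$.

Consider one of the $\beta$ factorizations $f=hh'$. As the roots of $f$ have degree $1$, the value at this point of a polynomial of weight $\leq w$ has degree $\leq w$. Suppose that $h$ receives $i$ roots of $h_+$. Since $2\sqrt{-c}\,b_1$ is the sum of the roots of $h'$ minus the sum of the roots of $h$, one has
\begin{equation}
\label{sigma}
\deg\big(c\sigma^2-(1-2i/m)^2q\big)<2.
\end{equation}
If $0<i<m$, then (\ref{Phi}) shows that $\deg(\Phi(c\sigma^2,q))<2M$, and hence that $s\sim q^N$.

The two other points are $(h_+,h_-)$ and $(h_-,h_+)$. They are defined over a field on which $\deg$ is integer-valued, so that (\ref{sigma}) reads $\deg(c\sigma^2-q)\leq 1$. As $(c\sigma^2-q)^2$ divides $q^M-\Phi(c\sigma^2,q)$, the first term of (\ref{adm}) has degree $\leq 2N-2$. It follows that $s\sim\sigma q^{N-1}$. The values of $\sigma$ at these two points are opposite. Multiplying the $\beta$ values of $s$, we get $-c\,\Nm(s)\sim q^{N\beta-1}$.
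\end{proof}

We now compute in the \textit{standard case}, where $f=(x_{j+1}^2+\lambda)^m$ with $\lambda=q+\mu$ for some $\mu\in K$. Set $\cO:=K[x_1,\dots,x_j,\sigma]/\langle c\sigma^2-\lambda\rangle$. The factorization given by $h=(X+\sqrt{-c}\,\sigma)^m$ induces a surjection $\cA(f,c)\to\cO$. It is simple where $\lambda\neq 0$, hence gives rise to a decomposition
\begin{equation}
\label{decomp}
\cA(f,c)[1/\lambda]=\cO[1/\lambda]\times\cA',
\end{equation}
where $\cA'$ has rank $\beta-2$. The eigenvalues of $c\sigma^2/\lambda$ on $\cA'$ are the $(1-2i/m)^2$ for $0<i<m$. By (\ref{Phi}) and the Cayley--Hamilton theorem, the image of $\Phi(c\sigma^2,\lambda)$ in (\ref{decomp}) is $(\lambda^M,0)$.

Let $p,v_0,v_1\in K[x_1,\dots,x_j]$, and set $v:=v_0+v_1\sigma$. If $\lambda^M$ divides $v-p$, we define
$$[v,p]:=p+\frac{v-p}{\lambda^M}\,\Phi(c\sigma^2,\lambda).$$
The image of this polynomial in (\ref{decomp}) is $(v,p)$. Consequently,
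\begin{equation}
\label{normpair}
\Nm([v,p])=p^{\beta-2}\,(v_0^2-v_1^2\lambda/c).
\end{equation}
Replacing $\lambda$ with $q$ in $\lambda^M$ or in $\Phi(c\sigma^2,\lambda)$ only changes terms of weight $\leq 2M-2$. Hence $[v,p]$ is admissible, with $p_1=p/\lambda^M$, as soon as the following holds:
\begin{equation}
\label{admpair}
\begin{gathered}
\lambda^M\textrm{ divides }p\textrm{ and }v,\hspace{1em} p\textrm{ is spherical of degree }2N,\\
\textrm{and }v-\sigma q^{N-1}\textrm{ has weight}\leq 2N-2.
\end{gathered}
\end{equation}
The \textit{standard admissible element} is $s=[\sigma\lambda^{N-1},\lambda^N]$. Its parameters are polynomial functions of $(c,\mu)$, and (\ref{normpair}) shows that it satisfies
\begin{equation}
\label{stdnorm}
-c\,\Nm(s)=\lambda^{N\beta-1}.
\end{equation}

\subsection{Paths of real factorizations}
\label{parpath}

In \S\ref{parpath}, we take $K=\R$ and $c=-1$. We fix $\xi=(\xi_1,\dots,\xi_e)\in(\R_{>0})^e$, and the standard case is understood to be that where $\mu=-|\xi|^2$. For $1\leq j\leq e$, let $\ell_j\subset\A^j_{\R}$ be the line parametrized by $x\mapsto(\xi_1,\dots,\xi_{j-1},x)$.

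A \textit{good path} of degree $2m$ in $j$ variables is a continuous family $(f_t)_{t\in[0,1]}$ of spherical polynomials of degree $2m$ in $\R[x_1,\dots,x_j]$ such that:
\begin{enumerate}
\item[(a)] One has $f_0=(q_j-|\xi|^2)^m$.
\item[(b)] One can write $f_t|_{\ell_j}=h_th'_t$, where $h_t,h'_t\in\R[x]$ are coprime, monic of degree $m$, and continuous in $t$.
\end{enumerate}

\begin{lem}
\label{lift}
Assume that $N$ is large. Let $(f_t)$ be a good path of degree $2m$ in $j+1$ variables, with $1\leq j<e$. After reparametrizing $(f_t)$ so that it is constant on an initial interval, there exist admissible elements $s_t$ such that $s_0$ is standard, the parameters of $s_t$ are continuous in $t$, and the norms of the $s_t\in\cA(f_t,-1)$ form a good path in $j$ variables.
\end{lem}

\begin{proof}
By Lemma \ref{spherical} and (\ref{stdnorm}), only condition (b) needs attention. It depends only on the restriction of $s_t$ to $\ell_j$. It suffices to construct this restriction: the difference between its parameters and the standard ones is a polynomial in $x$ and the $a_i,b_i$, which we extend to $\A^j_{\R}$ by substituting $x_j$ for $x$.

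We thus work over $\R[x]=\cO(\ell_j)$. There, one has $\lambda=x^2-\rho^2$, where $\rho:=(\xi_j^2+\dots+\xi_e^2)^{1/2}$. Note that $0<\xi_j<\rho$. The path $(s_t)$ is the concatenation of three paths. Along the first two, $f_t=f_0$ is kept constant.

\begin{Step}
Moving one root from $\rho$ to $\xi_j$.
\end{Step}

Let $\eta$ decrease from $\rho$ to $\xi_j$, and take $s=[v,p]$ with
$$v=\lambda^{N-1}\big(\sigma+\sqrt{\rho^2-\eta^2}\big)\hspace{1em}\textrm{ and }\hspace{1em}p=\lambda^{N-1}(x-\eta)(x+\rho).$$
This element satisfies (\ref{admpair}), and it is standard when $\eta=\rho$. By (\ref{normpair}),
$$\Nm(s)=\lambda^{(N-1)\beta}(x-\eta)^{\beta-1}(x+\eta)(x+\rho)^{\beta-2}.$$
Its factor $(x-\rho)^{(N-1)\beta}(x-\eta)^{\beta-1}$ has degree $N\beta-1$. It is coprime to the complementary factor, whose roots are negative. So (b) holds.

In the next two steps, we will ensure that
\begin{equation}
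\label{orders}
\mathrm{ord}_{\rho}(\Nm(s))=(N-1)\beta\hspace{1em}\textrm{ and }\hspace{1em}\mathrm{ord}_{\xi_j}(\Nm(s))=\beta-1.
\end{equation}
Condition (b) then continues to hold, with $h_t=(x-\rho)^{(N-1)\beta}(x-\xi_j)^{\beta-1}$.

\begin{Step}
Making $s$ divisible by $(x-\rho)^{N-1}$.
\end{Step}

At the end of Step 1, one has $v=(x-\rho)^{N-1}v^*$ and $p=(x-\rho)^{N-1}p^*$, where
$$v^*:=(x+\rho)^{N-1}\big(\sigma+(\rho^2-\xi_j^2)^{1/2}\big)\hspace{1em}\textrm{ and }\hspace{1em}p^*:=(x+\rho)^N(x-\xi_j).$$
Use the Chinese remainder theorem to choose $\delta\in\R[x]+\R[x]\sigma$ of weight $\leq 2M+3$ such that
$$\delta\equiv p^*-v^*\bmod (x-\rho)^{M+1}\hspace{1em}\textrm{ and }\hspace{1em}\delta\equiv 0\bmod (x+\rho)^M(x-\xi_j)^2.$$
Replace $v^*$ with $v^*+t\delta$ for $t\in[0,1]$. As $N$ is large, (\ref{admpair}) is preserved.

Let us check (\ref{orders}) by means of (\ref{normpair}). The norm from $\cO$ of $v^*+t\delta$ does not depend on $t$ modulo $(x-\xi_j)^2$, so it keeps a simple zero at $\xi_j$. Its value at $\rho$ is the square of the value of $v^*+t\delta$ at $(x,\sigma)=(\rho,0)$. The latter is nonzero, being a convex combination of the positive numbers $v^*(\rho,0)$ and $p^*(\rho)$. This proves (\ref{orders}).

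At the end of this path, one has an equality of polynomials $s=(x-\rho)^{N-1}s^*$, where $s^*:=[v^*+\delta,p^*]$. Moreover, $s^*\equiv p^*\bmod (x-\rho)$.

\begin{Step}
Following the path $(f_t)$.
\end{Step}

Let $\cA_t$ be the restriction of $\cA(f_t,-1)$ to $\ell_j$. It is a free $\R[x]$-module with basis $(\gamma_i)$. Its fiber at $x=\xi_j$ is the factorization algebra of $f_t|_{\ell_{j+1}}$, which has the two simple real points $(h_t,h'_t)$ and $(h'_t,h_t)$. Set $S:=\R[x]/\langle (x-\xi_j)^2\rangle$. By \'etaleness, these points yield a decomposition
$$\cA_t\otimes_{\R[x]}S=S\times S\times\cA'_t$$
whose idempotents are continuous in $t$. For $t=0$, it is induced by (\ref{decomp}), because $f_0|_{\ell_{j+1}}$ has only two coprime factorizations into monic factors of degree $m$. The image of $s^*$ in $\cA_0\otimes_{\R[x]}S$ is therefore $(v_+,v_-,p^*)$, for some $v_{\pm}\in S$ whose product has a simple zero at $\xi_j$.

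There are unique $r_{i,t}\in\R[x]$ of degree $\leq 1$ such that the image of
$$s^*_t:=s^*+(x-\rho)\sum_i r_{i,t}\gamma_i$$
in $\cA_t\otimes_{\R[x]}S$ is again $(v_+,v_-,p^*)$. They are continuous in $t$ and vanish for $t=0$. Define $s_t:=(x-\rho)^{N-1}s^*_t$. As $N$ is large, we have only added terms of weight $\leq 2N-2$, and $s_t$ is admissible.

Modulo $x-\rho$, the element $s^*_t$ is the nonzero constant $p^*(\rho)$. This gives the first equality of (\ref{orders}). Over $\R[[x-\xi_j]]$, the above decomposition lifts, and $s^*_t$ is the product of $x-\xi_j$ by a unit on the factor of rank $\beta-2$. The two other factors contribute a simple zero to the norm. This gives the second equality of (\ref{orders}).
\end{proof}

\subsection{The parameter space}
\label{parflip}

\begin{proof}[Proof of Proposition \ref{flip}]
\setcounter{Step}{0}
We proceed in five steps.

\begin{Step}
Reduction to the function field of a divisor in a quadric.
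\end{Step}

A representation of $-1$ as a sum of $n$ squares defines a morphism from $\Spec(L)$ to the smooth affine quadric $Q:=\{q_n+1=0\}\subset\A^n_{\R}$. Its image $y$ is not the generic point, because $\dim(Q)=n-1$. Choose an integral divisor $Z\subset Q$ that contains $y$ and is regular at $y$. If the proposition holds for $\R(Z)$, then it holds for $L$ with the same $(\Gamma,c,c')$, by specialization. So we may assume that $L=\R(Z)$.

By Noether normalization, we may suppose after an orthogonal change of coordinates that $\cO(Z)$ is finite over $\R[x_1,\dots,x_e]$. Let $g\in\R[x_1,\dots,x_e][X]$ be the minimal polynomial of an element of $\cO(Z)$ that generates $L$ over $\R(x_1,\dots,x_e)$. Choose $\xi\in(\R_{>0})^e$ such that $g(\xi,X)$ is separable. This polynomial has no real root. Indeed, such a root would be a smooth real point of the hypersurface $\{g=0\}$, whose function field $L$ is nonreal. It follows that $g$ has even degree. Separating the roots of $g(\xi,X)$ according to the sign of their imaginary part, we also see that $\cA(g,1)$ has a simple real point above $\xi$.

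\begin{Step}
Construction of a smooth variety $V$.
\end{Step}

Let $\beta$ be the rank of $\cA(g,1)$, let $(\gamma_i)$ be its basis, and let $N$ be a large integer. Consider a scalar $\mu$, a spherical polynomial $p$ of degree $2N$ and polynomials $r_i$ of degree $\leq N+1$, all in the variables $x_1,\dots,x_e$. Taking the norm from $\cA(g,1)$, define
\begin{equation}
\label{fe}
u:=\Nm\Big(p+\sum_i r_i\gamma_i\Big)\hspace{1em}\textrm{ and }\hspace{1em}f_e:=(q_e+1)u+(\mu-1)p^{\beta}.
\end{equation}
The multiplication table of the $\gamma_i$ does not depend on $N$. As $N$ is large, $u$ is therefore spherical of degree $2N\beta$, and $f_e$ is spherical of degree $2(N\beta+1)$.

Let $c$ be a nonzero scalar. For $j=e-1,\dots,1$ in turn, choose an admissible element $s_j\in\cA(f_{j+1},c)$ and set $f_j:=-c\,\Nm(s_j)$. At each stage, we fix a polynomial $\Phi$ and an integer large enough for Lemma \ref{lift} to apply. The $f_j$ are spherical by Lemma~\ref{spherical}.

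The choices of $c$, $\mu$, $p$, of the $r_i$ and of the parameters of the $s_j$ are parametrized by the open subset $P=\{c\neq 0\}$ of an affine space over $\R$. The coefficients of the monic polynomial $f_1(x_1)$ are regular functions on $P$. Let $V\subset\Spec(\cA(f_1,c))$ be the open subset of simple points. It is \'etale over $P$, hence smooth.

\begin{Step}
\label{stepiso}
Curves in $V$ give rise to isotropic forms.
\end{Step}

Let $\Gamma$ be a geometrically integral real curve, and consider a point of $V$ with values in $K:=\R(\Gamma)$. Over $K(x_1,\dots,x_e)$, the polynomial $f_1$ is a value of $\langle 1,c\rangle$, and $f_{j+1}$ is a value of $\langle 1,c\rangle\perp f_j\langle 1,c\rangle$ by Lemma \ref{reflex} (i). Since the values of $\langle 1,c\rangle$ are stable under products, we see by induction that $f_e$ is a value of $e\times\langle 1,c\rangle$.

In $L(\Gamma)$, the element $u$ is a sum of two squares by Lemma \ref{reflex} (ii), and so is $-(q_e+1)=x_{n-1}^2+x_n^2$. In addition, $p^{\beta}$ is a nonzero square. The identity
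$$f_e-(q_e+1)u+(1-\mu)p^{\beta}=0$$
thus shows that assertion (i) of the proposition holds with $c':=1-\mu$.

\begin{Step}
Two paths in $V(\R)$.
\end{Step}

For $c\neq 0$, take $\mu=c|\xi|^2$, $p=(q_e+\mu)^N$ and $r_i=0$, and let all the $s_j$ be standard. By (\ref{fe}) and (\ref{stdnorm}), each $f_j$ is a power of $q_j+\mu$. In particular, $f_1=(x_1^2+c|\xi|^2)^{m}$ for some $m$. The factorization with $h=(x_1+\sqrt{-c}\,|\xi|)^{m}$ is simple. We have defined a morphism of real varieties $\iota:\A^1_{\R}\setminus\{0\}\to V$. If $c>0$ is small, then $c$ and $c'$ are positive at $y_+:=\iota(c)$.

We now join $\iota(-1)$ to a point of $V(\R)$ at which $c$ and $c'$ are negative. Set $\lambda:=q_e-|\xi|^2$. Keep $c=-1$ and $p=\lambda^N$ fixed, and let $\mu$ increase from $-|\xi|^2$ to $2$. On the line $\ell_e$, one has $\lambda=x^2-\xi_e^2$. Define
$$w:=\frac{\lambda+1-\mu}{q_e+1}\in S:=\R[x]/\langle(x-\xi_e)^2\rangle.$$
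The simple real point found in Step 1 splits off a factor $S$ of $\cA(g,1)\otimes S$. Let $\varepsilon$ be its idempotent, and write $(w-1)(x+\xi_e)^N\varepsilon=\sum_i\delta_i(x)\gamma_i$ with $\deg(\delta_i)\leq 1$. We choose $r_i:=(x_e-\xi_e)^N\delta_i(x_e)$. These polynomials are continuous in $\mu$, and they vanish when $\mu=-|\xi|^2$.

On $\ell_e$, the element $p+\sum_ir_i\gamma_i$ is the product of $(x-\xi_e)^N$ by an element whose image in $\cA(g,1)\otimes S$ is $(x+\xi_e)^N(1+(w-1)\varepsilon)$. Hence
$$u\equiv\lambda^{N\beta}w\hspace{1em}\textrm{ and }\hspace{1em}f_e\equiv\lambda^{N\beta+1}\hspace{1em}\bmod (x-\xi_e)^{N\beta+2}.$$
So $f_e|_{\ell_e}$ vanishes at $\xi_e$ to order exactly half its degree, and the $f_e$ form a good path.

Applying Lemma \ref{lift} for $j=e-1,\dots,1$, we obtain a path in $P(\R)$ along which the $f_1$ form a good path. By condition (b), it lifts to $V(\R)$. After maybe exchanging $h_t$ and $h'_t$, the lift starts at $\iota(-1)$. At its endpoint $y_-$, one has $c=c'=-1$.

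\begin{Step}
Construction of $\Gamma$.
\end{Step}

Let $\overline{V}$ be a smooth projective compactification of the component of $V$ containing the image of $\iota$. The morphism $\iota$ extends to $\P^1_{\R}\to\overline{V}$. As $\P^1(\R)$ is connected, $y_+$ and $y_-$ lie in the same connected component of $\overline{V}(\R)$. They may then be joined by a Nash arc $[0,1]\to\overline{V}(\R)$. To see it, embed $\overline{V}(\R)$ in a Euclidean space, approximate a continuous path by a polynomial one with the same endpoints, and apply the retraction of a Nash tubular neighbourhood \cite[\S 8.9]{BCR}.

The Zariski closure of this arc is a geometrically integral curve that meets $V$. Let $\Gamma$ be its normalization. Assertion (i) holds by Step \ref{stepiso}, and (ii) holds because the arc lifts to $\Gamma(\R)$.
\end{proof}

\subsection{Saving one square}
\label{parkey}

We now turn assertion (ii) of Proposition \ref{flip} into an extension of odd degree. This is in the spirit of the description of real zero-cycles in terms of connected components by Colliot-Th\'el\`ene and Ischebeck \cite{CTI}.

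\begin{thm}
\label{key}
Let $n\geq 4$ be a power of two. Let $L$ be a field of transcendence degree $\leq n-2$ over $\R$ with $-1\in D_L(n)$. If $z\in L^*$ is such that $G(z)$ is a sum of two squares in $L$, then $z\in D_L(n)$.
\end{thm}

\begin{proof}
Since isotropic forms represent all elements, we may assume that $n\times\langle 1\rangle$ is anisotropic over $L$. Let $\Gamma$, $c$ and $c'$ be as in Proposition \ref{flip}, and set $\nu:=cc'$. Cut $\Gamma(\R)$ at the points where $\nu$ has odd order. Call the resulting open arcs and circles \textit{positive} or \textit{negative} pieces, according to the sign of $\nu$.

The function $c$ does not change sign on a positive piece. Otherwise, $c$ and $c'$ would both have odd order at some real point of $\Gamma$. The residue forms there of the form in Proposition \ref{flip} (i) would be $n\times\langle 1\rangle$ and $(n-1)\times\langle\pm1\rangle$. One of them would be isotropic over $L$, which we excluded.

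Choose a smooth function $\phi_0$ on $\Gamma(\R)$, with nonzero derivative at the cut points, that takes values in $(-1,1)$ on the negative pieces, in $(1,3)$ on the positive pieces where $c\geq 0$, and in $(-3,-1)$ on the positive pieces where $c\leq 0$. By Proposition \ref{flip} (ii), some negative arc lies between positive arcs of the two different kinds. We modify $\phi_0$ on these three arcs, subject to the same conditions except on the negative arc. There, we make it run from $3$ to $-3$ through $\infty$, with $|\phi_0|>3$ and with a single simple pole.

We may assume that $\phi_0$ coincides near this pole with some $\psi\in\R(\Gamma)$ that has no other real pole. Approximate $\phi_0-\psi$ in the $C^1$ topology by a rational function with no real poles that takes the same values at the cut points, and add $\psi$ back. The resulting $\phi\in\R(\Gamma)$ has all the properties required of $\phi_0$. Its only real pole is simple, so $\phi:\Gamma\to\P^1_{\R}$ has odd degree. At almost all real points, $\nu G(\phi)$ is positive, and $c\phi$ is positive if $\nu$ is. By Theorem \ref{witt},
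\begin{equation}
\label{wittcons}
\nu G(\phi)\in D_{\R(\Gamma)}(2)\hspace{1em}\textrm{ and }\hspace{1em}c\phi\in D_{\R(\Gamma)}(\langle 1,\nu\rangle).
\end{equation}

Let $E$ and $E'$ be the function fields of the conic $y_1^2+y_2^2=G(\phi)$ over $L(\phi)$ and over $L(\Gamma)$. The extension $E'/E$ has odd degree. By (\ref{wittcons}), one has $\nu\in D_{E'}(2)$ and $c\phi\in D_{E'}(3)$. The first fact shows that $\langle c'\rangle$ is a subform of $\langle c,c\rangle$ over $E'$. In view of Proposition \ref{flip} (i), the form $n\times\langle 1,c\rangle$ is isotropic over $E'$, so that $-c\in D_{E'}(n)$. As $D_{E'}(n)$ is a group that also contains $-1$ and $c\phi$, it contains $\phi$. By Springer's theorem, $\phi\in D_E(n)$.

Now $E$ is the function field of the smooth affine surface $\{y_1^2+y_2^2=G(\phi)\}$ over $L$. By hypothesis, this surface has an $L$-point at which $\phi=z$. Specializing at this point concludes the proof.
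\end{proof}

\section{Upper bounds}
\label{secdesc}

In \S\ref{parnash}, we gather a few facts about Nash functions on tori. We use them in \S\ref{pardesc} to descend representations of $-1$, and we prove the upper bounds in \S\ref{parmain}.

For $j\geq 0$, let $R_j$ be the coordinate ring of the product of $j$ copies of the real affine conic $\{u^2+v^2=1\}$. Its set of real points is the torus $T^j:=(S^1)^j$. Set $F_j:=\Frac(R_j)$. Let $\cN_j$ be the ring of Nash functions on $T^j$, that is, of analytic functions that are algebraic over $F_j$ (see \cite[Chapter 8]{BCR}). Set $E_j:=\Frac(\cN_j)$. Forgetting the last circle yields an inclusion $F_{j-1}\subset F_j$. An element of $R_j$ is said to be \textit{positive} if it is positive at all points of $T^j$.

\subsection{Nash functions on tori}
\label{parnash}

Let $B$ be a domain that contains $R_j$ and is finite over it. Let $\Sigma(B)\subset\Spec(B)(\C)$ be the inverse image of $T^j$. It is a compact semi-algebraic set of dimension $j$ that is stable under complex conjugation.

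\begin{lem}
\label{approx}
\begin{enumerate}
\item[(i)] Any continuous function $\Sigma(B)\to\C$ that commutes with complex conjugation is a uniform limit of elements of $B$.
\item[(ii)] If $v\in B$ has positive real part on $\Sigma(B)$, then $v$ is a square in $B\otimes_{R_j}\cN_j$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Fix $\epsilon>0$. For all $x\in T^j$, some element of $B$ agrees with the given function on the finite fiber above $x$, hence is $\epsilon$-close to it above a neighbourhood of $x$. Combine finitely many of these elements by means of a partition of unity on $T^j$, and approximate this partition of unity by elements of $R_j$.

(ii) Let $\chi\in R_j[X]$ be the minimal polynomial of $v$. For $x\in T^j$, the roots of $\chi_x\in\R[X]$ are values of $v$ on $\Sigma(B)$. So $X$ has a unique square root $w_x\in\R[X]/\langle\chi_x\rangle$ whose values at these roots have positive real part. As $w_x$ is invertible, the implicit function theorem shows that its coefficients are Nash functions of $x$. It remains to substitute $v$ for $X$.
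\end{proof}

The next lemma is the Fej\'er--Riesz theorem with parameters.

\begin{lem}
\label{fejer}
If $j\geq 1$, positive elements of $R_j$ are sums of two squares in the field $F_j\otimes_{F_{j-1}}E_{j-1}$.
\end{lem}

\begin{proof}
Let $X$ be the stereographic coordinate on the last circle. A positive element of $R_j$ may be written as $t_0f/(X^2+1)^m$, where $t_0\in R_{j-1}$ is positive and $f\in\cN_{j-1}[X]$ is monic of degree $2m$, with no real root at any point of $T^{j-1}$. Separating the roots of $f$ according to the sign of their imaginary part defines a continuous family of simple real points of $\cA(f,1)$. It is Nash by \'etaleness, so that $f=A^2+B^2$ in $\cN_{j-1}[X]$. Since $t_0$ is a square in $\cN_{j-1}$, the lemma follows.
\end{proof}

The proof of the following lemma begins with the argument behind the Artin--Mazur description of Nash functions \cite[\S 8.4]{BCR}.

\begin{lem}
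\label{separate}
Let $F\subset E_j$ be a finite extension of $F_j$. There exist $z\in F$ and positive elements $t,t'\in R_j$ such that $\Nm_{F/F_j}(z)=-t$ and $G(z)\in D_F(\langle 1,t'\rangle)$.
\end{lem}

\begin{proof}
Let $B$ be the integral closure of $R_j$ in $F$. As rings of analytic germs are normal, one has $B\subset\cN_j$. This inclusion defines a continuous section of $\Sigma(B)\to T^j$. Let $\Sigma_0$ be its image.

Fix $x\in T^j$ and let $\widehat{R}$ be the completion of $R_j$ at $x$. The ring $B\otimes_{R_j}\widehat{R}$ is a product of normal local domains of dimension $j$. Taylor expansion at $x$ maps one of these factors onto $\widehat{R}$, necessarily isomorphically. Hence $\Spec(B)\to\Spec(R_j)$ is \'etale along $\Sigma_0$, and $\Sigma_0$ is open and closed in $\Sigma(B)$.

By Lemma \ref{approx} (i), some $z\in B$ is close to $-2$ on $\Sigma_0$ and close to $2$ on $\Sigma(B)\setminus\Sigma_0$. The value of $\Nm_{F/F_j}(z)\in R_j$ at $x$ is the product of the values of $z$ above $x$, counted with multiplicities. The point of $\Sigma_0$ has multiplicity one. The other real points, and the pairs of conjugate points, contribute positive factors. So $t:=-\Nm_{F/F_j}(z)$ is positive.

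The function $G(z)$ is close to $15$ on $\Sigma(B)$. By Lemma \ref{approx} (ii), it is a square in $F\otimes_{F_j}F'$ for some finite extension $F'\subset E_j$ of $F_j$. By what we have just proven, there is a positive $t'\in R_j$ such that $-t'$ is a norm from $F'$. Theorem \ref{norm}, applied to the $F$-algebra $F\otimes_{F_j}F'$, shows that $-t'\in D_F(\langle 1,-G(z)\rangle)$. Equivalently, $G(z)\in D_F(\langle 1,t'\rangle)$.
\end{proof}

\subsection{Descent}
\label{pardesc}

\begin{prop}
\label{descent}
Let $n\geq 4$ be a power of two. Let $K\supset F_j$ be a field of transcendence degree $\leq n-2$ over $\R$, in which all positive elements of $R_j$ are sums of two squares. If $-1$ is a sum of $n$ squares in $K\otimes_{F_j}E_j$, then $-1\in D_K(n)$.
\end{prop}

\begin{proof}
We will use the following observation twice. Let $K'/K$ and $F/F_j$ be finite extensions, and let $z\in F$ be such that $-\Nm_{F/F_j}(z)$ is a positive element of $R_j$. Suppose that, in $K'\otimes_{F_j}F$, the element $-1$ is a sum of $n$ squares and $G(z)$ is a sum of two squares. Then $-1\in D_{K'}(n)$. Indeed, $z$ is a sum of $n$ squares in all the residue fields of $K'\otimes_{F_j}F$, by Theorem \ref{key}. The group $D_{K'}(n)$ thus contains $\Nm_{F/F_j}(z)$ by Theorem \ref{norm}, and it contains $-\Nm_{F/F_j}(z)$ by hypothesis.

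Choose a finite extension $F\subset E_j$ of $F_j$ such that $-1$ is a sum of $n$ squares in $K\otimes_{F_j}F$. Let $z$ and $t'$ be as in Lemma \ref{separate}. The observation applies to $K'=K(\sqrt{t'})$, and shows that $-1$ is a sum of $n$ squares in $K(\sqrt{t'})$.

If $t'$ is a square in $K$, we are done. Otherwise, choose $w\in R_j$ close to $2/\sqrt{t'}$ on $T^j$, and set $z':=w\sqrt{t'}\in F_j(\sqrt{t'})$. Then $-\Nm(z')=w^2t'$ and $G(z')$ are elements of $R_j$ that are close to $4$ and to $15$ respectively, hence positive. The observation now applies to $K'=K$, to the extension $F_j(\sqrt{t'})$ and to $z'$.
\end{proof}

\subsection{Levels and Pythagoras numbers}
\label{parmain}

\begin{thm}
\label{level}
Let $K$ be a nonreal field of transcendence degree $d$ over $\R$. If $d\leq 2^k-2$, then $s(K)\leq 2^k$. In particular, $s(K)\leq 2d+2$.
\end{thm}

\begin{proof}
The second assertion follows from the first by choosing $k$ minimal. We may assume that $K$ is finitely generated and that $d\geq 1$, so that $n:=2^k\geq 4$. Let $X$ be a smooth projective model of $K$. As $K$ is nonreal, $X(\R)=\varnothing$.

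Choose $d$ general real pencils of hypersurfaces of degree $l\geq d$ on $X$. We claim that any $d$ complex members, one from each pencil, have finite intersection. Indeed, containing a given subvariety of positive dimension imposes at least $l+1$ conditions on a hypersurface of degree $l$. Choosing the hypersurfaces one after the other, we see that the $d$-tuples with infinite intersection form a subset of codimension $\geq l+1>d$. The claim follows by a dimension count.

The closure $Y$ of the graph of the rational map $X\dashrightarrow(\P^1_{\R})^d$ defined by these pencils is therefore finite over $(\P^1_{\R})^d$. View $\Spec(R_d)$ as an open subset of $(\P^1_{\R})^d$, and let $\Spec(B)\subset Y$ be its inverse image. One has $F_d\subset K=\Frac(B)$. We will show by decreasing induction on $0\leq j\leq d$ that
\begin{equation}
\label{induction}
-1\textrm{ is a sum of }n\textrm{ squares in }K\otimes_{F_j}E_j.
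\end{equation}
As $F_0=E_0=\R$, this will prove the theorem.

Since $Y$ maps to $X$, complex conjugation acts freely on $\Sigma(B)$. This space has dimension $d$ and admits an equivariant triangulation, and $S^d$ is $(d-1)$-connected. So there is a continuous map $(\alpha_0,\dots,\alpha_d):\Sigma(B)\to S^d$ that transforms conjugation into the antipodal involution. Use Lemma \ref{approx} (i) to approximate $\sqrt{-1}\,\alpha_i$ by $v_i\in B$. Then $-\sum_iv_i^2$ is close to $1$ on $\Sigma(B)$, hence is a square in $B\otimes_{R_d}\cN_d$ by Lemma \ref{approx} (ii). As $d+1\leq n$, this proves (\ref{induction}) for $j=d$.

Assume that (\ref{induction}) holds for some $j\geq 1$. The ring $K\otimes_{F_{j-1}}E_{j-1}$ is a finite product of fields that are algebraic over $K$. Each of them satisfies the hypotheses of Proposition \ref{descent}, by Lemma \ref{fejer} and by (\ref{induction}). So (\ref{induction}) holds for $j-1$.
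\end{proof}

\begin{thm}
\label{pyth}
Let $K$ be a formally real field of transcendence degree $d$ over $\R$, and fix $k\geq 1$. Assume that $d\leq 2^k-2$, or that $d=2^k-1$ and $K=\R(x_1,\dots,x_d)$. Then $p(K)\leq 2^k+d+1$.
\end{thm}

\begin{proof}
In the second case, combine Theorem \ref{level} and Theorem \ref{pfister} (iii).

In the first case, let $f\in K^*$ be a sum of squares. Set $r:=2^k-1-d\geq 1$ and $\varphi:=r\times\langle 1\rangle\perp\langle f\rangle$. The function field of the projective quadric $\{\varphi=0\}$ over $K$ is nonreal, of transcendence degree $2^k-2$ over $\R$. By Theorem \ref{level}, the anisotropic Pfister form $2^{k+1}\times\langle 1\rangle$ becomes hyperbolic over it. The Cassels--Pfister subform theorem \cite[X, \S 4]{Lam} then shows that $\varphi$ is a subform of $2^{k+1}\times\langle 1\rangle$ over $K$. By Witt cancellation, $f$ is a sum of $2^{k+1}-r=2^k+d+1$ squares.
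\end{proof}

\begin{rem}
Theorem \ref{pyth} has no counterpart in the local rings considered in \cite{bad}, even at points that are not bad. Indeed, $\R[x,y,z]_{\langle x,y,z\rangle}$ has infinite Pythagoras number, by a theorem of Choi, Dai, Lam and Reznick \cite{CDLR}.
\end{rem}

\section{Varieties of large level}
\label{seclower}

This last section is devoted to Theorem \ref{th2}. Cohomology is taken with $\Z/2$ coefficients. If $X$ is a real variety with no real points, we let $|X|$ be the quotient of $X(\C)$ by complex conjugation, and $\omega\in H^1(|X|)$ be the class of the double cover $X(\C)\to|X|$.

We start with a variant of \cite[Proposition 2.1]{BO}, whose proof relies on the same degeneration.

\begin{lem}
\label{BOlem}
Let $W$ be a smooth projective variety over $\overline{\Q}$, and let $E$ be a complex elliptic curve with transcendental $j$-invariant. Fix $\alpha_1\in H^1(W(\C))$ and $\alpha_2\in H^1(E(\C))$. Then $\int_C\alpha_1\alpha_2=0$ for all smooth projective complex curves $C$ mapping to $W_{\C}\times E$.
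\end{lem}

\begin{proof}
We may assume that $C$ is connected and dominates $E$. Let $\cL$ be the $2$-torsion line bundle on $W$ associated with $\alpha_1$. By the projection formula, it suffices to show that $\Nm_{C/E}(\cL|_C)\in\Pic(E)[2]=E[2]$ vanishes. Suppose it does not. Write $E$ as $y^2=x(x-1)(x-\tau)$, in such a way that this point is $(0,0)$. The number $\tau$ is transcendental.

All the data are defined over a finitely generated extension of $\overline{\Q}(\tau)$. Endow it with a discrete valuation that is trivial on $\overline{\Q}$ and positive on $\tau$. After a finite extension, $C$ has a regular semistable model $\cC$ over the valuation ring. The rational map $\cC\dashrightarrow W$ is defined away from finitely many closed points, so $\cL|_C$ extends to a $2$-torsion line bundle on $\cC$. This extension has degree $0$ on all the components of the special fiber. Hence $\cL|_C$ lies in the identity component of the N\'eron model of the Jacobian of $C$ (see \cite[\S 9.5]{BLR}). Its norm then lies in the identity component of the N\'eron model of $E$. This is absurd, as $(0,0)$ specializes to the node of $y^2=x^2(x-1)$.
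\end{proof}

\begin{thm}
\label{example}
For all $k\geq 1$, there exists a smooth projective real variety $X$ of dimension $2^k$ with $X(\R)=\varnothing$ and $s(\R(X))=2^{k+1}$.
\end{thm}

\begin{proof}
\setcounter{Step}{0}
Set $n:=2^k$.

\begin{Step}
Construction of two candidates for $X$.
\end{Step}

For $r\geq 1$, let $g_0,\dots,g_r$ be general positive definite quadratic forms in $x_0,\dots,x_r$. The subvariety of $\P^{2r+1}_{\R}$ with equations $y_i^2=g_i(x)$ is smooth and geometrically connected of dimension $r$, and the involution $y\mapsto-y$ acts freely on it. Its real locus has a connected component $\{[x:\sqrt{g_0(x)}:\dots:\sqrt{g_r(x)}]\mid x\in S^r\}$, which is a sphere on which the involution is antipodal. The real locus of the quotient therefore has a component diffeomorphic to $\P^r(\R)$.

Let $W_1$ be such a quotient with $r=n$, defined over $\Q$. Let $W_2$ be such a quotient with $r=1$. It is the genus one curve $w^2=g_0g_1$, and we choose it with transcendental $j$-invariant. Set $W:=W_1\times W_2$, and let $\Omega\simeq\P^n(\R)\times\P^1(\R)$ be the product of the above components. The two double covers define classes $\alpha_1$ and $\alpha_2$ of degree $1$ on the quotient of $W(\C)\setminus W(\R)$ by complex conjugation.

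By the Stone--Weierstrass theorem, some very ample line bundle $\cL$ on $W$ has two sections $\sigma_0$ and $\sigma_1$ with no real zeros, such that $\sigma_1/\sigma_0$ is negative on $\Omega$ and positive on $W(\R)\setminus\Omega$. After a small perturbation, their zero loci $X_0$ and $X_1$ are smooth and geometrically connected of dimension $n$.

\begin{Step}
One of the varieties $X\in\{X_0,X_1\}$ satisfies
\begin{equation}
\label{number}
\int_{|X|}\omega^{2n-2}\alpha_1\alpha_2=1.
\end{equation}
\end{Step}

Remove from $W(\C)$ a small invariant open tubular neighbourhood of $W(\R)$, and take the quotient by complex conjugation. We get a compact manifold $U$, on which $\cL$ induces a real vector bundle of rank $2$. As the normal bundle of $W(\R)$ in $W(\C)$ is isomorphic to its tangent bundle, the boundary $\partial U$ is the projectivized tangent bundle of $W(\R)$, and $\omega|_{\partial U}$ is the tautological class.

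On $\partial U$, the section $\sigma_1$ is homotopic through nowhere vanishing sections to $-\sigma_0$ above $\Omega$, and to $\sigma_0$ elsewhere. Let $\eta$ be a smooth odd function on the sphere bundle of $T_{\Omega}$ that vanishes transversally. It defines a hypersurface $H\subset\P(T_{\Omega})$ dual to $\omega$. The homotopy $(t+\sqrt{-1}\,(1-t^2)\eta)\sigma_0$ from $-\sigma_0$ to $\sigma_0$, where $t\in[-1,1]$, vanishes transversally along $H\times\{0\}$ and nowhere else. Two transverse sections that agree and do not vanish on the boundary have homologous zero loci. Inserting these homotopies in a collar, we deduce that $[\,|X_0|\,]+[\,|X_1|\,]=[H]$ in $H_{2n}(U)$.

Let $a_1$ and $a_2$ be the generators of $H^1(\P^n(\R))$ and $H^1(\P^1(\R))$. On $\P(T_{\Omega})$, the class $\alpha_i$ is the pull-back of $a_i$. As $T_{\Omega}$ has rank $n+1$, the push-forward of $\omega^{2n-1}$ to $\Omega$ is the term of degree $n-1$ of the inverse $(1+a_1)^{-n-1}$ of the total Stiefel--Whitney class of $\Omega$. Consequently,
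$$\int_H\omega^{2n-2}\alpha_1\alpha_2=\int_{\P(T_{\Omega})}\omega^{2n-1}a_1a_2=\binom{2n-1}{n-1}\int_{\Omega}a_1^na_2.$$
This binomial coefficient is odd because $n$ is a power of two. So $X_0$ or $X_1$ satisfies~(\ref{number}).

\begin{Step}
Computation of the level.
\end{Step}

Since $n\leq 2n-2$, Theorem \ref{level} shows that $s(\R(X))\leq 2n$. If equality fails, then $s(\R(X))\leq n$ by Theorem \ref{pfister} (ii). There is then a rational map from $X$ to the quadric $Q:=\{x_0^2+\dots+x_n^2=0\}\subset\P^n_{\R}$. Resolve it into a morphism $\phi:X'\to Q$, with $X'$ smooth, projective and birational over $X$. Equality (\ref{number}) remains valid on $X'$.

The manifold $|Q|$ is the Grassmannian of planes in $\R^{n+1}$, and $\omega$ is its Pl\"ucker hyperplane class. The degree $\frac{1}{n}\binom{2n-2}{n-1}$ of this Grassmannian is odd, again because $n$ is a power of two. So $\omega^{2n-2}\in H^{2n-2}(|Q|)$ is the class of a point. The fiber of $|X'|\to|Q|$ above the image of a general $y\in Q(\C)$ is identified with the smooth complex curve $C:=\phi^{-1}(y)$. Thus (\ref{number}) means that $\int_C\alpha_1\alpha_2=1$. This contradicts Lemma \ref{BOlem}.
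\end{proof}

\begin{thm}
\label{pythlower}
If $k\geq 1$ and $d>2^k$, then $p(\R(x_1,\dots,x_d))>2^{k+1}$.
\end{thm}

\begin{proof}
Let $X$ be as in Theorem \ref{example}. The function field of $X\times\A_{\R}^{d-1-2^k}$ has level $2^{k+1}$, and it is a finite extension of $\R(x_1,\dots,x_{d-1})$. It remains to apply Theorem~\ref{pfister}~(iii).
\end{proof}

\end{document}
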